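\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On symplectic rational plane curves with one cusp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we solve the symplectic isotopy problem for rational unicuspidal curves in the complex projective plane. We show that every such curve is equisingularly symplectically isotopic to a complex curve, whatever its degree and its number of Puiseux pairs. The proof applies Donaldson's diagonalization theorem to a singular rational homology projective plane associated with the curve.
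\end{abstract}

\maketitle

\section{Introduction}

A \emph{symplectic rational cuspidal curve} is a subset $\bar C\subset\CP^2$, homeomorphic to $S^2$, which is a $J$-holomorphic curve for an almost complex structure $J$ tamed by the Fubini--Study form and integrable near the singular points of $\bar C$. Its singular points are cusps, that is, irreducible plane curve germs. It is \emph{unicuspidal} if it has exactly one singular point. Two such curves are \emph{symplectically isotopic} if they are joined by a path of such curves along which the topological types of the cusps are constant.

The following problem was taken up by Golla and Starkston \cite{GS}.

\begin{problem}[Symplectic isotopy problem for rational cuspidal curves]\label{prob:isotopy}
Is every symplectic rational cuspidal curve in $\CP^2$ symplectically isotopic to a complex curve?
\end{problem}

A positive answer is known in low degree and for the simplest cusps.

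\begin{theorem}[\cite{GS,GK}]\label{thm:known}
A symplectic rational cuspidal curve is symplectically isotopic to a complex curve if its degree is at most $7$, or if it is unicuspidal and the link of its cusp is a torus knot.
\end{theorem}

The second case concerns cusps with one Puiseux pair, whose possible types form a short list. In general, a rational unicuspidal curve can have arbitrarily many Puiseux pairs; see \cite{DS} for a survey of the complex examples. The aim of this article is to settle Problem \ref{prob:isotopy} for all curves with one cusp.

\begin{theorem}\label{thm:main}
Every symplectic rational unicuspidal curve in $\CP^2$ is symplectically isotopic to a complex curve.
\end{theorem}

\begin{corollary}
A topological type of cusp occurs on a symplectic rational unicuspidal curve of degree $d$ if and only if it occurs on a complex rational unicuspidal curve of degree $d$.
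\end{corollary}

\subsection*{Rulings of the resolution}
Let $X\to\CP^2$ be the minimal normal crossing resolution of the cusp. Let $C$ be the strict transform of $\bar C$, let $Q$ be the reduced exceptional divisor, and set $D=C+Q$. A \emph{$J$-fiber} is a $J$-holomorphic cycle, supported on a normal crossing tree of embedded spheres, whose weighted graph and multiplicities are those of the total transform of a sphere of square zero under a sequence of blow-ups. Theorem \ref{thm:main} is the combination of the next two results.

\begin{theorem}\label{thm:ruling}
After a perturbation of $J$ away from $D$, and possibly further blow-ups over the cusp, there is a $J$-fiber $F$ with $D\cdot F\leq3$.
\end{theorem}

\begin{theorem}\label{thm:realization}
If there is a $J$-fiber $F$ with $D\cdot F\leq3$, then $\bar C$ is symplectically isotopic to a complex curve.
\end{theorem}

If $C^2\geq-2$, the required fiber is contained in $D$; for $C^2=-2$ compare \cite{Tono}. The difficulty is the case $C^2\leq-3$. There we use the method by which Jo, Park and Park \cite{JPP24} restrict the singularities of rational homology projective planes: remove cone neighborhoods of the singular points, close up the resulting manifold with $b_2=1$ by definite pieces, and apply Donaldson's theorem. As in their later work \cite{JPP26}, we follow the canonical class through the gluing; it becomes a vector $(3,1,\dots,1)$. Lattice embeddings have also been applied to surgeries on torus knots and their cables in \cite{AGLL,Lokteva}.

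Our rational homology plane is obtained by collapsing all of $D$ except the last exceptional curve. One of its three singular points need not be a quotient singularity, but it is sandwiched in the sense of \cite{dJvS}, and this provides a definite filling. We use the lattice embedding not only as an obstruction but also as a source of curves. One of its unit vectors determines a class on $X$ which has a $J$-holomorphic representative, and this yields a sphere meeting $D$ exactly once. The Fox--Milnor condition then produces the fiber. This last step is in the spirit of the knot-theoretic treatment of the Lin--Zaidenberg theorem by Neumann and Rudolph \cite{NR}.

\begin{remark}
We do not address curves with two or more cusps. For those, deleting the last exceptional curve over one cusp does not in general leave a negative definite divisor.
\end{remark}

\section{Preliminaries}

We write $d$ for the degree of $\bar C$, $H$ for the class of a line, $K$ for the canonical class of $X$, and $n=-C^2$. The components of $D$ form a basis of $H_2(X;\Q)$.

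\subsection{The Resolution of a Cusp}\label{subsec:resolution}
Let $p_1,p_2,\dots$ be the centers of the blow-ups, and let $E_i\subset X$ be the curve created by $p_i$. A center other than $p_1$ is \emph{free} if it lies on only one exceptional curve. The last curve $E$ is the only $(-1)$-curve in $Q$. The divisor $D-E$ has three connected components: the curve $C$, a tree $G$ containing $E_1$, and a chain $T=T_1+\dots+T_l$, where $T_1$ meets $E$. Let $N$ be the component of $G$ meeting $E$. Put
\[
b_i=-T_i^2,\qquad q=\det T,\qquad q_1=\det(T-T_1),\qquad q_*=q-q_1,
\]
where $\det$ is the determinant of the negative of the intersection matrix. Thus $q/q_1$ is the Hirzebruch--Jung continued fraction $[b_1,\dots,b_l]$.

Let $p_{j+1}$ be the last free center and put $G_0=E_j$. Together with $G_0$, the later curves form a chain
\[
G_0,\ G_1,\ \dots,\ G_r=N,\ E,\ T_1,\ \dots,\ T_l\qquad(r\geq0).
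\]
We call this the \emph{first description} of $G$.

The curve $N$ is a branching component of $D$ exactly when $r=0$ and $p_j$ lies on two exceptional curves. In that case $T$ consists of $q-1$ curves of square $-2$, and $N^2=-q-1$. Moreover $G-N$ is the disjoint union of a tree $Y$ containing $E_1$ and a chain $T'$. There is then a \emph{second description} of $G$. We redefine $j$ so that $p_{j+1}$ is the last free center preceding the one that creates $N$, and again put $G_0=E_j$. The later curves of $G$ form a chain $G_1,G_2,\dots$ attached to $G_0$, in which $N=G_r$ with $r\geq1$, and the curves after $N$ make up $T'$. If $N$ is not branching, we put $Y=G-N$ and $T'=\emptyset$.

In either description, $e$ denotes the total exceptional class of $p_j$. At least two later centers lie on $G_0$, so $m:=e\cdot C\geq2$.

\begin{lemma}\label{lem:lambda}
We have $-dK=3C+\sum_{B\subset Q}\lambda_BB$, where
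\begin{align*}
q\lambda_{T_1}&=3nq_1+d\,\bigl(q-1-(n-1)q_1\bigr),\\
q\lambda_N&=(q-nq_*)(d-3)+d(q_*+1),\\
\lambda_{T_1}+\lambda_N-\lambda_E&=d-3.
\end{align*}
\end{lemma}

\begin{proof}
Pairing with $H$ gives the coefficient of $C$. Let $\mu_B=\lambda_B-d$ be the coefficients of $-d(K+D)$. The number $(K+D)\cdot B$ is the valence of $B$ in $D$ minus $2$. Pairing with $C$, with the $T_i$, and with $E$ gives, in turn,
\[
\mu_E=3n-(n-1)d,\qquad q\mu_{T_1}=q_1\mu_E-d,\qquad \mu_N=\mu_E-\mu_{T_1}-3.\qedhere
\]
\end{proof}

\subsection{Results on Pseudoholomorphic Curves}
The structure $J$ lifts to $X$, where it is tamed by a symplectic form $\omega$. Since $dH$ is an effective cycle on $D$ which pairs nonnegatively with its own components, $H$ pairs nonnegatively with every $J$-curve. The same holds for a $J$-fiber.

\begin{proposition}[\cite{Taubes,LL}]\label{prop:effective}
If $A\in H^2(X;\Z)$ is nonzero, $A^2\geq K\cdot A$ and $H\cdot A\geq0$, then $A$ is represented by an effective $J$-holomorphic cycle.
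\end{proposition}

Indeed, by wall crossing and Taubes' theorem, one of $A$ and $K-A$ is so represented, and $H\cdot(K-A)<0$.

\begin{proposition}[\cite{McDuff,LZ1,LZ2,Zhang}]\label{prop:ruling}
If $F$ is a $J$-fiber, then every point of $X$ lies on a unique effective $J$-holomorphic cycle in the class of $F$, and each of these cycles is a $J$-fiber. Only finitely many are reducible, and the others are the fibers of a smooth $S^2$-bundle. If $\#F'$ denotes the number of components of a fiber $F'$, then $b_2(X)=2+\sum_{F'}(\#F'-1)$.
\end{proposition}

We also need the following combinatorial fact.

\begin{lemma}[{\cite[Section 4]{Fujita}}]\label{lem:fiber}
A reducible fiber contains a $(-1)$-curve. If it contains only one, say $L$, then $L$ has multiplicity at least $2$ and exactly two components have multiplicity $1$. A connected component of the complement of $L$ which does not contain both of them is a chain.
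\end{lemma}

Until Section \ref{sec:realization} we take $J$ generic away from $C$ and from a small neighborhood of $Q$. Then every component of a reducible fiber which is not in $D$ is a $(-1)$-curve.

\subsection{Topological and Smooth Obstructions}

\subsubsection{The Fox--Milnor Condition}

\begin{proposition}\label{prop:FM}
Let $\mathcal T$ be a tree of $b_2(Z)+1$ embedded spheres, meeting transversally, in a closed simply-connected $4$-manifold $Z$. Suppose that they span $H_2(Z;\Q)$ and that $\sum_v\theta_v[v]=0$ with nonzero integers $\theta_v$. If $|\theta_v|$ attains its maximum at only one vertex, then that vertex has even valence.
\end{proposition}

\begin{proof}
The exterior $W$ of $\mathcal T$ has the rational homology of a circle. Sending the meridian of $v$ to $\theta_v$ defines a nonzero homomorphism $H_1(W;\Z)\to\Z$, so $W$ is acyclic over $\Q(t)$ \cite{Milnor68}. By duality \cite{Milnor62}, the torsion of $\partial W$ is $f(t)f(t^{-1})$ up to a unit of $\Q[t^{\pm1}]$, for some $f\in\Q(t)$. Hence it has even order at each root of unity.

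On the other hand, $\partial W$ is a union of products of a meridian with a sphere having $\operatorname{val}(v)$ holes. Its torsion is therefore $\prod_v(t^{\theta_v}-1)^{\operatorname{val}(v)-2}$. Take the order at a primitive root of unity of order $\max|\theta_v|$.
\end{proof}

\subsubsection{Definite Fillings}\label{subsubsec:models}
Assume $n\geq3$. For each $P\in\{C,T,G\}$ we construct a \emph{model}, that is, a configuration with the weighted graph of $P$ in an iterated blow-up of $\mathbb C^2$.

For $C$ and $T$, we blow up the origin to create $C$ or $T_1$, and a general point of each $T_i$ to create $T_{i+1}$. For $G$, we fix a description, perform the blow-ups $p_1,\dots,p_j$, and blow up a general point of each $G_i$ to create $G_{i+1}$. In all three cases we then blow up general points of the curves until the self-intersections are correct. We call these last points \emph{leaves}. The two descriptions of $G$ give its \emph{first} and \emph{second models}. We fix a leaf $*$ on $N$. The curve $G_0$ carries a leaf different from $*$.

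Let $\Lambda_P$ be the lattice with the exceptional classes as an orthonormal basis; its dot product is the negative of the intersection form. Let $\one$ be the sum of the basis vectors. We write $\eps_C$, $\eps_T$, $\eps_i$ and $\eps_a$ for the classes of the points creating $C$, $T_1$, $G_i$ and of a leaf $a$.

The curves of $P$ and the leaves form a basis of $\Lambda_P$. So the orthogonal complement $V_P$ of the curves has a basis indexed by the leaves, in which the vector of a leaf has coefficient $1$ on that leaf and $0$ on the other leaves. We denote these vectors by $\gamma_1,\dots,\gamma_{n-1}$ for $C$, by $\tau_a$ for $T$, and by $u_a$ for $G$. We have $\gamma_a=\eps_C+\eps_a$. For a leaf on $T_i$, the vector $\tau_a$ is the sum of $\eps_a$ and the classes creating $T_1,\dots,T_i$. For a leaf on $G_i$,
\[
u_a=u+\eps_1+\dots+\eps_i+\eps_a,
\]
where $u$ has positive coordinates $k_1,\dots,k_j$ on $p_1,\dots,p_j$ and no others. Here $k_j=1$, and each earlier $k_i$ is a sum of some of the later ones.

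\begin{lemma}\label{lem:subset}
Let $a$ be a leaf on $G_0$, and let $s$ be an integer with $1\leq s\leq|u_a|$. Then there is a sum $y_s$ of distinct classes among those of $p_1,\dots,p_{j-1}$ such that $y_s\cdot u_b=s-1$ for all leaves $b$ of $G$.
\end{lemma}

\begin{proof}
Since $|u_a|<1+k_1+\dots+k_j$, we have $s-1\leq k_1+\dots+k_{j-1}$. Since $k_i\leq1+k_{i+1}+\dots+k_{j-1}$ for $i<j$, every integer from $0$ to this bound is a subset sum of $k_1,\dots,k_{j-1}$.
\end{proof}

\begin{lemma}\label{lem:dual}
In the first model of $G$, list the leaves as $a_0=*,a_1,\dots$ in order of nonincreasing index of the curve $G_i$ carrying them. There are $l+1$ leaves, and the vectors $v_i=u_{a_{i-1}}-u_{a_i}$ satisfy $|v_i|^2=b_i$, $v_i\cdot v_{i+1}=-1$, and $v_i\cdot v_{i'}=0$ for $|i-i'|\geq2$.
\end{lemma}

\begin{proof}
Only the number of leaves and the norms need checking. We use induction on the number of blow-ups. After $p_{j+2}$ we have $T=[2]$ and two leaves on $G_0$. Blowing up $E\cap T_1$ increases both $b_1$ and $|v_1|^2$ by one. Blowing up $E\cap N$ adds a $(-2)$-curve at the beginning of $T$ and a leaf on $N$, hence a vector of norm $2$ at the beginning of the list.
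\end{proof}

\subsubsection{Donaldson's Diagonalization Theorem}
Put $\Lambda=\Lambda_C\oplus\Lambda_T\oplus\Lambda_G$, $V=V_C\oplus V_T\oplus V_G$, and $\rho=\operatorname{rank}V+1$.

\begin{proposition}\label{prop:Donaldson}
There is an isometric embedding $V\hookrightarrow\Z^\rho$ with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item A pair $(x,y)\in\Z^\rho\oplus\Lambda$ with $x\cdot v=y\cdot v$ for all $v\in V$ determines a class in $H^2(X;\Z)$, and $(x,y)\cdot(x',y')=x\cdot x'-y\cdot y'$. A curve $B$ of $D-E$ is $(0,B)$.
\item If $A\in H^2(X;\Z)$ and $y\in\Lambda$ satisfy $A\cdot B=-y\cdot B$ for all curves $B$ of $D-E$, then $A=(x,y)$ for some $x$.
\item $K=(c,\one)$, where one coordinate of $c$ is $\pm3$ and the others are $\pm1$.
\item $E=(-\eta,\,\eps_*-\eps_C-\eps_T)$, where $|\eta|^2=c\cdot\eta=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X^0$ be the complement in $X$ of open plumbed neighborhoods of $C$, $T$ and $G$. It has $b_2=b_2^+=1$, and its boundary components are rational homology spheres. Compactify each model to a connected sum of copies of $\overline{\CP}{}^2$, and let $W_P$ be the complement of the plumbing $P$ in it. As the curves span a primitive sublattice, $H_1(W_P;\Z)=0$ and $H^2(W_P;\Z)=V_P^*$. The closed manifold
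\[
Z=(-X^0)\cup W_C\cup W_T\cup W_G
\]
is smooth and negative definite, with $b_2=\rho$. By Donaldson's theorem \cite{Donaldson}, the negative of its intersection lattice is $\Z^\rho$.

Given $(x,y)$ as in (1), lift $x$ to $H^2(Z;\Z)$. The two classes agree on each $W_P$, hence on its boundary. So $x|_{X^0}$ and the restrictions of $y$ to the plumbings glue to a class on $X$. It does not depend on the lift because $H^2(X;\Z)$ is torsion-free. The product formula follows by splitting classes over $\Q$, since the contributions of the $W_P$ cancel. The same gluing in reverse proves (2).

By adjunction and (2), $K=(c,\one)$ for some $c$. Every $x$ belongs to a pair $(x,y)$, and $K$ and $\one$ are characteristic, so $c$ is characteristic. Moreover
\[
|c|^2=K^2+\operatorname{rank}\Lambda=\bigl(10-b_2(X)\bigr)+\bigl(b_2(X)-1\bigr)+(\rho-1)=\rho+8,
\]
which gives (3). Finally, (4) follows from (2) and $E^2=K\cdot E=-1$.
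\end{proof}

\section{The Lattice Embedding}\label{sec:lattice}

Throughout this section $n\geq3$. Our goal is the following statement.

\begin{proposition}\label{prop:class}
We have $l\geq n$ and $b_1=\dots=b_{n-1}=2$. Moreover, one of the following holds.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $N$ is branching and $(n,q)=(3,7)$.
\item There is an effective $J$-holomorphic cycle $A$ with $A^2=K\cdot A<0$ which has intersection number zero with every component of $D-Y$.
\end{enumerate}
\end{proposition}

\subsection{A Normal Form}
Fix a model of $G$. By Proposition \ref{prop:Donaldson}(4),
\[
\eta\cdot\gamma_a=\eta\cdot\tau_a=1,\qquad\eta\cdot u_*=-1,\qquad\eta\cdot u_a=0\quad(a\neq*).
\]
The $n$ vectors $\gamma_a,\eta$ have norm $2$ and pairwise products $1$. Such vectors share a common basis vector, unless $n=3$ and they are $e_1+e_2$, $e_1+e_3$, $e_2+e_3$ in a suitable basis. The exception cannot occur, since the sum of the three vectors pairs to $1$ with $\tau_a$. Hence there are orthonormal vectors $f_0,\dots,f_n$ with
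\[
\gamma_a=f_0-f_a,\qquad\eta=f_0-f_n.
\]
Choose the signs of the remaining basis vectors so that $c$ is positive on them, and let $c'$ be the corresponding part of $c$. Since $c\cdot\gamma_a=c\cdot\eta=2$, there are two cases.

\medskip
\textbf{Case 1:} $c=3f_0+f_1+\dots+f_n+c'$, and all coordinates of $c'$ are $1$.

\textbf{Case 2:} $c=f_0-f_1-\dots-f_n+c'$, and one coordinate of $c'$ is $3$.
\medskip

Put $\Sigma=f_0+\dots+f_{n-1}$ and $\Psi(z)=z\cdot(z-c)$. A vector $z$ orthogonal to $V_C$ has the form
\[
z=t\Sigma+(t-z\cdot\eta)f_n+z',\qquad t=t(z)\in\Z,
\]
with $z'$ orthogonal to all $f_i$. Then $\Psi(z)=\Psi_0+\Psi(z')$, where $\Psi_0$ is given in Table \ref{tab:psi}. Each coordinate contributes nonnegatively to $\Psi(z')$, except that in Case 2 the one where $c'$ equals $3$ may contribute $-2$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
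$z\cdot\eta$ & Case 1 & Case 2\\ \hline
$1$ & $(n+1)t^2-(n+5)t+2$ & $(n+1)t^2+(n-3)t$\\
$0$ & $(n+1)t^2-(n+3)t$ & $(n+1)t^2+(n-1)t$\\
$-1$ & $(n+1)t(t-1)$ & $(n+1)t(t+1)+2$
\end{tabular}
\caption{The contribution $\Psi_0$ of $f_0,\dots,f_n$ to $\Psi(z)$.}
\label{tab:psi}
\end{table}

A leaf $a\neq*$ on $G_i$ is \emph{inner} if $i\leq r$, and \emph{outer} otherwise. Outer leaves occur only in the second model. Put $z_a=u_*-u_a$ for inner leaves and $z_a=u_a-u_*$ for outer leaves, so that $z_a\cdot\eta$ is $-1$ and $1$ respectively. For $z\in V$ we can compute $\Psi(z)=z\cdot(z-\one)$ in $\Lambda$, and we find
\[
\Psi(\tau_a)=0,\qquad\Psi(z_a)=\Psi(v_i)=2.
\]
Note also that if $t(z_a)=0$ for all $a\neq*$, then for some integer $s$,
\begin{equation}\label{eq:s}
f_n\cdot u_*=s+1,\qquad f_n\cdot u_a=s\quad(a\neq*).
\end{equation}

\begin{lemma}\label{lem:degree}
If $A=(f_n,y)$ is a class with $A\cdot C=0$, then $H\cdot A\geq0$.
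\end{lemma}

\begin{proof}
The class $H+\frac dnC$ is orthogonal to $D-E$, so it equals $(w,0)$ for a rational vector $w$ orthogonal to $V$. Its square is $1+d^2/n$, and its product with $E$ is $d/n$. Put $h=H\cdot A=w\cdot f_n$. Then $w\cdot f_i=h-d/n$ for $i<n$, so
\[
n(h-d/n)^2+h^2\leq1+d^2/n.
\]
This reads $(n+1)h^2-2dh\leq1$, which excludes $h\leq-1$.
\end{proof}

\subsection{Obstructions}
In Case 2, Table \ref{tab:psi} gives $t(\tau_a)=0$, so $f_n\cdot\tau_a=-1$ for every leaf of $T$.

\begin{lemma}\label{lem:allzero}
In Case 2, we have $t(z_a)\neq0$ for some leaf $a\neq*$ of $G$.
\end{lemma}

\begin{proof}
Otherwise \eqref{eq:s} holds, and we can form $B=(f_n,\,-\eps_T+\eps_*+s\eps_0)-se$. Its products with $T_1$, $N$, $E$, $C$ are $1$, $1$, $-1$, $-sm$. It is orthogonal to the rest of $D$, and $K\cdot B=-1$. Lemma \ref{lem:lambda} gives $d=-3sm+d-3$. This is impossible because $m\geq2$.
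\end{proof}

\begin{lemma}\label{lem:case2first}
Case 2 does not occur for the first model.
\end{lemma}

\begin{proof}
By Table \ref{tab:psi}, each $t(v_i)$ and each $t(z_{a_i})=t(v_1)+\dots+t(v_i)$ is $0$ or $-1$. By Lemma \ref{lem:allzero}, there is exactly one index $i$ with $t(v_i)=-1$.

Suppose $i\geq2$. For small $\lambda>0$ consider $z=f_n+\lambda\Sigma$, of norm $1+n\lambda^2$. It pairs with $V_T$ as $-\eps_T$ does, so its projection to $V_T\otimes\mathbb R$ has norm $1-q_1/q$. Its projection to the span of $v_1,\dots,v_l$ is $v_1^*-(1+n\lambda)v_i^*$, in terms of the dual basis. Let $\Delta\geq2$ and $\Delta'\geq1$ be the determinants of the chains $(b_1,\dots,b_{i-1})$ and $(b_{i+1},\dots,b_l)$. By Lemma \ref{lem:dual},
\[
|v_1^*|^2=q_1/q,\qquad v_1^*\cdot v_i^*=\Delta'/q,\qquad|v_i^*|^2=\Delta\Delta'/q.
\]
The two subspaces are orthogonal, so
\[
n\lambda^2\geq(1+n\lambda)\bigl((1+n\lambda)\Delta-2\bigr)\Delta'/q\geq2n\lambda/q.
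\]
This fails for small $\lambda$.

Thus $i=1$. Then $s:=f_n\cdot u_a$ is the same for all leaves, and $v_1=-\Sigma+v_1'$. We have $v_1'\neq0$, since otherwise $u_*\cdot v_1=b_1-1=n-1$ would be divisible by $n$. Hence $b_1\geq n+1$, so $q>nq_1$ and $\lambda_{T_1}>0$. The class $(f_n,\,-\eps_T+s\eps_0)-se$ has products $1$ with $T_1$ and $-sm$ with $C$, and it is orthogonal to $K$ and to the rest of $D$. By Lemma \ref{lem:lambda}, $3sm=\lambda_{T_1}$, so $s\geq1$.

With $y_s$ as in Lemma \ref{lem:subset}, put
\[
A=\Bigl(f_n,\ -\eps_T+y_s+\sum_a\eps_a\Bigr),
\]
the sum being over all leaves of $G$. Then $A^2=K\cdot A$ and $A\cdot C=0$, so $A$ is effective by Lemma \ref{lem:degree} and Proposition \ref{prop:effective}. Since $|v_1|^2\geq n+1$, we have $r\geq n-1$, and $G_r,\dots,G_{r-n+2}$ are $(-2)$-curves carrying no leaf other than $*$. Therefore
\[
F=C+nE+(n-1)G_r+\dots+G_{r-n+2}
\]
is a $J$-fiber. But $A\cdot E=-1$ and $A\cdot G_r=1$, and $A$ is orthogonal to the other components of $F$. So $F\cdot A=-1$, a contradiction.
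\end{proof}

\begin{lemma}\label{lem:case1}
We have $l\geq n$ and $b_1=\dots=b_{n-1}=2$. If $N$ is branching, then $q-n\in\{1,4\}$. For any model in Case 1, we have $t(z_a)=0$ for all $a\neq*$, unless it is the second model and $(n,q)=(3,7)$.
\end{lemma}

\begin{proof}
Consider a model in Case 1; by Lemma \ref{lem:case2first}, the first model is one. Table \ref{tab:psi} gives $\tau_a=\Sigma+\tau_a'$ with $\Psi(\tau_a')=2$. So $|\tau_a|^2\geq n+1$, which means that no leaf of $T$ lies on $T_1,\dots,T_{n-1}$. This proves the first assertion.

Call a coordinate \emph{special} if it equals $-1$ or $2$. If $\Psi(z')=2k\leq4$, then $z'$ has $k$ special coordinates and all its other coordinates are $0$ or $1$. Each special coordinate of $z'$ or of $\tau_b'$ accounts for at most $-1$ in their product, so $z'\cdot\tau_b'\geq-1-k$. On the other hand, $z_a\cdot\tau_b=0$ gives $z_a'\cdot\tau_b'=-n\,t(z_a)$. By Table \ref{tab:psi}, if $t(z_a)\neq0$, then $(t,k)=(1,1)$ for an inner leaf, and $(t,k)=(1,2)$ or $(2,0)$ for an outer leaf. The inequality leaves only an outer leaf with $t=1$ and $n=3$. In that case $z_a'\cdot\tau_b'=-3$ forces $|\tau_b'|^2\geq2$.

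If $N$ is branching, then $V_T$ is generated by one vector $\tau$ of norm $q$. The first model has $q$ leaves, all on $N$, and $\rho=n+q+1$. Its $q-1$ vectors $z_a$ have norm $2$ and $t=0$, so each involves $f_n$ and one further coordinate, and these coordinates are distinct. As $\tau$ is orthogonal to the $z_a$, only one coordinate remains for $\tau'$. Hence $q-n=|\tau'|^2\in\{1,4\}$. The exception found above in the second model thus requires $(n,q)=(3,7)$.
\end{proof}

\begin{lemma}\label{lem:case2second}
Case 2 does not occur for the second model.
\end{lemma}

\begin{proof}
Here $q\geq4$ by Lemma \ref{lem:case1}. There are $q-2$ leaves $b\neq*$ on $N$. Each $z_b$ has norm $2$, so $t(z_b)=0$ and $z_b=f_n+g_b$, where the $g_b$ are orthonormal and $c\cdot g_b=1$. The generator of $V_T$ has norm $q$ and is orthogonal to all $z_b$. So it is $\tau=-f_n+\sum_bg_b+g$ for a further unit vector $g$, and $\Psi(\tau)=0$ gives $c\cdot g=1$.

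For any other leaf $a\neq*$, put $t=t(z_a)$ and $\kappa=-z_a\cdot\eta=\pm1$. From $z_a\cdot z_b=\kappa$ and $z_a\cdot\tau=0$ we get
\[
z_a\cdot g_b=-t,\qquad z_a\cdot g=\kappa+(q-1)t.
\]
If $t\neq0$, these coordinates contribute at least $6$ to $\Psi(z_a)=2$, while all the others together contribute at least $-2$. So $t=0$ for every leaf, contrary to Lemma \ref{lem:allzero}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:class}}
The first assertion is part of Lemma \ref{lem:case1}. It gives $q/q_1<n/(n-1)$, that is,
\begin{equation}\label{eq:qstar}
q>nq_*.
\end{equation}
Assume that (1) fails. Use the second model if $N$ is branching, and the first model otherwise. By the preceding lemmas we are in Case 1, $f_n$ is orthogonal to $V_C\oplus V_T$, and \eqref{eq:s} holds.

The class $(f_n,\,\eps_*+s\eps_0)-se$ has products $1$ with $N$ and $-sm$ with $C$, and it is orthogonal to $K$ and to the rest of $D$. Lemma \ref{lem:lambda} gives $3sm=\lambda_N$, which is positive by \eqref{eq:qstar}. Thus $s\geq1$. Put
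\[
A=\Bigl(f_n,\ y_s+\eps_r+\eps_*+\sum_a\eps_a\Bigr),
\]
the sum being over the leaves on $G_0,\dots,G_{r-1}$. The second entry pairs with the vectors $u_a$ as in \eqref{eq:s}, so $A$ is defined. That entry is a sum of at least two distinct basis vectors, so $A^2=K\cdot A<0$. Direct computation shows that $A$ is orthogonal to $C$, $E$, $N$ and to the components of $T$ and $T'$. Finally, $A$ is effective by Lemma \ref{lem:degree} and Proposition \ref{prop:effective}.\qed

\section{The Existence of a Ruling (Proof of Theorem \ref{thm:ruling})}

\subsection{The Case $C^2\geq-2$}
If $n\leq0$, blow up $-n$ times the point where $C$ meets the exceptional divisor, and take $F=C$. Then $D\cdot F=1$. If $n=1$, take $F=C+E$, for which $D\cdot F=2$. If $n=2$, let $B$ be the curve created just before $E$. It is a $(-2)$-curve which meets $E$ and at most one other component of $D$. So $F=C+2E+B$ is a $J$-fiber with $D\cdot F\leq3$.

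\subsection{The Case $C^2\leq-3$}
By Proposition \ref{prop:class},
\[
F_0=C+nE+(n-1)T_1+\dots+T_{n-1}
\]
is a $J$-fiber. The only components of $D$ that are horizontal for its ruling are $S=T_n$ and $N$, with $F_0\cdot S=1$ and $F_0\cdot N=n$.

For a fiber $F'\neq F_0$, let $\sigma(F')$ be the number of its components not in $D$. Since $D$ is a tree, $\sigma(F')\geq1$. Since $D$ has $b_2(X)$ components, Proposition \ref{prop:ruling} gives
\begin{equation}\label{eq:sigma}
\sum_{F'\neq F_0}\bigl(\sigma(F')-1\bigr)=1.
\end{equation}

We first dispose of alternative (1) of Proposition \ref{prop:class}.

\begin{lemma}
If $N$ is branching and $(n,q)=(3,7)$, then there is a $J$-fiber $F$ with $D\cdot F\leq3$.
\end{lemma}

\begin{proof}
The $(-2)$-curves $T_4,T_5,T_6$ lie in one fiber $F_1$. Let $\mu_4=1,\mu_5,\mu_6$ be their multiplicities. Let $\alpha_i$ be the total multiplicity of the components of $F_1$ which meet $T_i$ and are not in $D$. Then
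\[
\mu_5=2-\alpha_4,\qquad\mu_6=2\mu_5-1-\alpha_5,\qquad\alpha_6=2\mu_6-\mu_5.
\]
The multiplicity of a $(-1)$-curve is the sum of the multiplicities of its neighbors, so $\alpha_i=0$ or $\alpha_i\geq\mu_i$. Hence $(\alpha_4,\alpha_5,\alpha_6)$ is $(1,0,1)$, $(0,2,0)$ or $(0,0,4)$.

In the first case, $F_1$ consists of $T_4,T_5,T_6$ and two $(-1)$-curves. By \eqref{eq:sigma}, the fiber containing $T'$ then consists of curves of $G$ and a single $(-1)$-curve. By Lemma \ref{lem:fiber}, the section $S$ cannot meet that fiber, which is absurd. In the second case, $F_1$ consists of $T_4,T_5,T_6$ and one curve of multiplicity $2$, contrary to $N\cdot F_1=3$.

In the third case, $T_6$ has multiplicity $3$ and meets a $(-1)$-curve $L$ of multiplicity $4$. This curve is disjoint from $N$ and has exactly one other neighbor in $F_1$. So $F=E+T+L$ is a $J$-fiber with $D\cdot F\leq3$.
\end{proof}

From now on, let $A$ be as in alternative (2).

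\begin{lemma}\label{lem:line}
There is a $(-1)$-curve $L\not\subset D$, contained in a fiber, which meets $D$ transversally in a single point, and this point lies on $Y$.
\end{lemma}

\begin{proof}
Since $A\cdot F_0=0$, all components of $A$ are vertical. Since $A\cdot N=A\cdot S=0$, they are disjoint from $N$ and $S$. If a curve $B$ of $D-Y$ is not a component of $A$, then $A\cdot B=0$ shows that no component of $A$ meets it; in particular, the neighbors of $B$ are not components of $A$. Since $D-Y$ is connected, the support of $A$ is disjoint from $D-Y$.

The curves of $Y$ pair nonnegatively with $K$, whereas $K\cdot A<0$. So $A$ has a component $L\not\subset D$. It meets $D$, because $D$ spans the rational homology, and therefore it meets $Y$. The connected divisor $Y+L$ lies in a fiber, which is a normal crossing tree. Hence $L\cdot Y=1$.
\end{proof}

Contract $(-1)$-curves in $Y+L$ and in its successive images for as long as possible, and call the result $Y^\circ$.

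\begin{lemma}\label{lem:chain}
The divisor $Y^\circ$ is empty or is a chain of curves of square at most $-2$.
\end{lemma}

\begin{proof}
Let $F_1$ be the fiber containing $Y+L$. The section $S$ and the other components of $D$ in $F_1$ are disjoint from $Y+L$. So $F_1$ contains a second curve $L'\not\subset D$, and by \eqref{eq:sigma} it contains no third. If $Y^\circ\neq\emptyset$, then the image of $L'$ is the only $(-1)$-curve in the image of $F_1$, and $Y^\circ$ is a connected component of its complement. The component of multiplicity $1$ met by $S$ is not in $Y^\circ$. Now apply Lemma \ref{lem:fiber}.
\end{proof}

Next, in the tree $D+L$, contract only those $(-1)$-curves of $Y+L$ and of its images which have valence at most $2$, again for as long as possible. Let $\mathcal T$ be the resulting tree, and let $Y'$ and $N'$ be the images of $Y+L$ and $N$. If $Y'\neq\emptyset$, let $B$ be its component meeting $N'$.

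A $(-1)$-curve of $Y'$ has at most two neighbors in $Y'$, since $Y'$ is part of a fiber. So it must be $B$, and then $B$ has valence $3$ in $\mathcal T$. It follows that $Y'$ is obtained from $Y^\circ$, or from a point, by a possibly empty sequence of blow-ups along the image of $N$. Each center after the first lies on the preceding exceptional curve, and the last curve created is $B$.

The components of $\mathcal T$ satisfy a nontrivial integral relation $\sum_v\theta_v[v]=0$. The divisors $C$, $T$, $T'$ and $Y'$ are negative definite, so all coefficients are determined by those of $E$ and $N'$. Pairing the relation with $C$, the $T_i$ and $E$ gives
\[
\theta_{N'}=\Bigl(1-\frac1n-\frac{q_1}q\Bigr)\theta_E=-\frac{q-nq_*}{nq}\,\theta_E.
\]
By \eqref{eq:qstar}, we can choose the sign so that $0<\theta_{N'}<M:=-\theta_E$. Then $-M<\theta_v<0$ on $C$ and $T$, while $0<\theta_v<\theta_{N'}$ on $T'$, and $\theta_v>0$ on $Y'$.

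\begin{lemma}\label{lem:balance}
The divisor $Y'$ is nonempty and $\theta_B=M$.
\end{lemma}

\begin{proof}
Suppose first that $Y'\neq\emptyset$. We claim that $B$ is the only vertex of $Y'$ at which $\theta$ attains its maximum over $Y'$. On the chain $Y^\circ$, whose curves have square at most $-2$, the maximum is attained only on curves meeting the image of $N$. Each subsequent blow-up creates a curve whose coefficient is the sum, with multiplicities, of the coefficients of the curves through its center. These include the image of $N$, so the new coefficient exceeds all earlier ones in $Y'$. This proves the claim.

If $B$ has valence at most $2$, then $Y'=Y^\circ$ is a chain attached to $N'$ at one end, and $\theta_B<\theta_{N'}<M$. Otherwise $B$ has valence $3$. So if $Y'=\emptyset$ or $\theta_B\neq M$, then $|\theta_v|$ attains its maximum over $\mathcal T$ at only one vertex, and this vertex is $E$ or a trivalent $B$. This contradicts Proposition \ref{prop:FM}.
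\end{proof}

Pair the relation with $N'$. The terms of $B$ and $E$ cancel by Lemma \ref{lem:balance}. If $T'$ were nonempty, its component meeting $N'$ would have coefficient $-(N')^2\theta_{N'}$, which is impossible because that coefficient lies strictly between $0$ and $\theta_{N'}$. Hence $T'=\emptyset$ and $(N')^2=0$. The total transform $F$ of $N'$ is a $J$-fiber. Only $E$ and $B$ meet $N'$ in $\mathcal T$, so $D\cdot F\leq2$. This concludes the proof of Theorem \ref{thm:ruling}.

\section{Realizations (Proof of Theorem \ref{thm:realization})}\label{sec:realization}

Call an almost complex structure on $X$ \emph{admissible} if it is tamed by some symplectic form, makes $D$ holomorphic, and is integrable near $Q$. Paths of admissible structures are understood to be integrable on a fixed neighborhood of $Q$. Two admissible structures which agree near $Q$ and are tamed by the same form are joined by such a path, because the fiberwise spaces of tame structures are contractible. This covers the generic perturbation made earlier.

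\begin{lemma}\label{lem:descent}
Suppose that a path $J_t$ of admissible structures joins the lift of the original structure to one for which $X$ is a rational complex surface. Then $\bar C$ is symplectically isotopic to a complex curve.
\end{lemma}

\begin{proof}
Contract $Q$ holomorphically for each $J_t$. This gives a smooth family of almost complex manifolds $(Z_t,\bar J_t)$, starting with $\CP^2$, and a family of curves $\bar C_t\subset Z_t$. The cusps have constant resolution graph.

Each $\bar J_t$ is tamed by a symplectic form. Otherwise, by Sullivan's criterion \cite{Sullivan}, it would carry a nonzero exact positive $(1,1)$-current. Using a local potential near the cusp, where $\bar J_t$ is integrable, we could pull this back to such a current for $J_t$, which is impossible.

The surface $Z_1$ is rational with $b_2=1$, so it is the complex projective plane. Taming is an open convex condition. We can therefore choose taming forms smoothly in $t$, of constant cohomology class, and equal to the Fubini--Study forms at both ends. Moser's argument turns $\bar C_t$ into a symplectic isotopy in $\CP^2$, ending at the image of a complex curve under a symplectomorphism. The symplectomorphism group of $\CP^2$ is connected \cite{Gromov}, and the lemma follows.
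\end{proof}

Let $F$ be a $J$-fiber with $k=D\cdot F\leq3$.

\medskip
\textbf{Step 1: Integrability near the special fibers.}
A tame structure can be made integrable near a pseudoholomorphic normal crossing divisor by a $C^0$-small change that keeps the divisor holomorphic. The change is local and is not needed where the structure is already integrable; see \cite{Sikorav}. Apply this first near $D$, and then near $F$, keeping $J$ fixed near $Q$.

Call a fiber \emph{special} if it is reducible, lies in $D$, or meets $D$ in fewer than $k$ points. By positivity of intersections, each horizontal component of $D$ is a branched cover of the base, so there are finitely many special fibers. Make $J$ integrable near them as well, keeping it fixed near $D$. No new special fiber appears: the old ones already account for $b_2(X)$, for the nodes of $D$, and for all the ramification of its horizontal components.

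A neighborhood of each special fiber is now a complex surface fibered holomorphically over a disk. So the ruling is a smooth map $\pi\colon X\to S^2$. Choose a complex structure on $S^2$ which agrees with those of these disks near the special values.

\medskip
\textbf{Step 2: A global complex structure.}
Over a nonspecial value, the fiber is a Riemann sphere with $k$ marked points cut out by $D$. Since $k\leq3$, all these marked spheres are isomorphic. The nonspecial part of $X$ is therefore associated with a smooth principal bundle whose structure group is the complex Lie group of automorphisms of $\CP^1$ preserving a set of $k$ points.

Near the special values, $J$ defines a $\bar\partial$-operator on this principal bundle. Extend it by a partition of unity. Over a Riemann surface every $\bar\partial$-operator is integrable. We obtain a complex structure $J'$ on $X$ for which $\pi$ and $D$ are holomorphic, and which agrees with $J$ near the special fibers and on the vertical tangent spaces. In particular, $(X,J')$ is a rational surface.

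Let $\nu$ be an area form on $S^2$, and put $\omega_R=\omega+R\pi^*\nu$. The fibers are $J$-holomorphic, so $\omega_R$ tames $J$ for all $R\geq0$. It tames $J'$ for large $R$ by Thurston's argument \cite{Thurston}: where $J'\neq J$, the map $\pi$ is a $J'$-holomorphic submersion and $\omega$ is positive on its fibers.

\medskip
\textbf{Step 3: An admissible path from $J$ to $J'$.}
The two structures agree near the vertical components of $D$ and near its nodes. Let $S$ be a horizontal component. Choose along $S$ a field of transverse $J$-complex lines which is vertical wherever $J\neq J'$. Choose a tubular neighborhood whose fibers are tangent to this field. Near each node of $D$ on $S$, we take it to be a holomorphic product chart in which the other branch of $D$ is a fiber.

Pull back $J$ by the dilation of the tubular fibers with factor $\lambda\in(0,1]$. This gives a path of integrable germs along $S$ which is constant on $TX|_S$ and near the nodes. It extends smoothly to $\lambda=0$, where it is the structure of a holomorphic line bundle. Do the same for $J'$. A holomorphic line bundle structure consists of a complex structure on $S$ and a $\bar\partial$-operator, so we can interpolate between the two limits, changing nothing where they agree.

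Altogether we have a path of integrable germs along $D$, from $J$ to $J'$, for which $D$ is holomorphic. Along $D$ these structures either equal $J$, or preserve the vertical tangent space and agree with $J$ on it. The estimate of Step 2 shows that $\omega_R$ tames all of them for large $R$. By contractibility of the spaces of tame structures, the path of germs extends to a path of $\omega_R$-tame structures on $X$ from $J$ to $J'$.

Lemma \ref{lem:descent} now applies. This concludes the proofs of Theorem \ref{thm:realization} and Theorem \ref{thm:main}.

\begin{thebibliography}{AGLL}

\bibitem[AGLL]{AGLL} P. Aceto, M. Golla, K. Larson, and A. G. Lecuona, \emph{Surgeries on torus knots, rational balls, and cabling}, arXiv:2008.06760.

\bibitem[dJvS]{dJvS} T. de Jong and D. van Straten, \emph{Deformation theory of sandwiched singularities}, Duke Math. J. 95 (1998).

\bibitem[DS]{DS} K. DeVleming and N. Singh, \emph{Rational unicuspidal plane curves of low degree}, arXiv:2311.15922.

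\bibitem[Don]{Donaldson} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. 26 (1987).

\bibitem[Fuj]{Fujita} T. Fujita, \emph{On the topology of non-complete algebraic surfaces}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982).

\bibitem[GK]{GK} M. Golla and F. K\"utle, \emph{Symplectic isotopy of rational cuspidal sextics and septics}, Int. Math. Res. Not. (2023).

\bibitem[GS]{GS} M. Golla and L. Starkston, \emph{The symplectic isotopy problem for rational cuspidal curves}, Compos. Math. 158 (2022).

\bibitem[Gro]{Gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem[JPP1]{JPP24} W. Jo, J. Park, and K. Park, \emph{On rational homology projective planes with quotient singularities of small indices}, arXiv preprint (2024).

\bibitem[JPP2]{JPP26} W. Jo, J. Park, and K. Park, \emph{The algebraic Montgomery--Yang problem}, arXiv:2607.06686.

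\bibitem[LL]{LL} T.-J. Li and A. Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995).

\bibitem[LZ1]{LZ1} T.-J. Li and W. Zhang, \emph{$J$-holomorphic curves in a nef class}, Int. Math. Res. Not. (2015).

\bibitem[LZ2]{LZ2} T.-J. Li and W. Zhang, \emph{Almost K\"ahler forms on rational $4$-manifolds}, Amer. J. Math. 137 (2015).

\bibitem[Lok]{Lokteva} L. Lokteva, \emph{Surgeries on iterated torus knots bounding rational homology $4$-balls}, arXiv:2110.05459.

\bibitem[McD]{McDuff} D. McDuff, \emph{The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. 3 (1990).

\bibitem[Mil1]{Milnor62} J. Milnor, \emph{A duality theorem for Reidemeister torsion}, Ann. of Math. 76 (1962).

\bibitem[Mil2]{Milnor68} J. Milnor, \emph{Infinite cyclic coverings}, Conference on the Topology of Manifolds, Prindle, Weber \& Schmidt, 1968.

\bibitem[NR]{NR} W. Neumann and L. Rudolph, \emph{Unfoldings in knot theory}, Math. Ann. 278 (1987).

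\bibitem[Sik]{Sikorav} J.-C. Sikorav, \emph{The gluing construction for normally generic $J$-holomorphic curves}, Fields Inst. Commun. 35 (2003).

\bibitem[Sul]{Sullivan} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem[Tau]{Taubes} C. H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).

\bibitem[Thu]{Thurston} W. P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem[Ton]{Tono} K. Tono, \emph{On Orevkov's rational cuspidal plane curves}, arXiv:0909.2554.

\bibitem[Zha]{Zhang} W. Zhang, \emph{Moduli space of $J$-holomorphic subvarieties}, Selecta Math. 27 (2021).

\end{thebibliography}

\end{document}
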